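\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{repA}{Theorem~\ref{thm:uMv}}
\newtheorem*{repB}{Theorem~\ref{thm:Mv}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tr}{\intercal}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spn}{span}

\title{Cell Probe Lower Bounds for Matrix-Vector Multiplication\\ with Arbitrary Succinct Encodings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chakraborty, Kamma and Larsen [STOC'18] proved polynomial cell probe lower bounds for succinct
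matrix-vector multiplication, assuming that the data structure is systematic, that is, keeps the matrix
verbatim. We remove this assumption over every finite field. Suppose an $n\times n$ matrix over $\F_2$ is
encoded in any way in $n^2+r$ bits, where $r=o(n^2)$, using cells of $w$ bits. We show that computing the
single bit $u^\tr Mv$ without error takes $\Omega(n^3/(r+wn))$ probes. Thus a data structure with $O(n)$
spare words must read a constant fraction of its memory. To our knowledge, no bound above $\Omega(n)$ was
known for arbitrary encodings once $r\ge n$. The result extends to every family of matrices, in terms of
its entropy alone. For computing $Mv$ with bounded error we prove a bound of $\Omega(n^3/(r+wn\lg n))$. As
consequences we obtain unconditional polynomial lower bounds for succinct dynamic determinant and dynamic
triangle counting. The proofs use a new argument that erases the memory one cell at a time.
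\end{abstract}

\section{Introduction}

In the matrix-vector problem we preprocess an $n\times n$ matrix $M$ and must then return $Mv$ for query
vectors $v$. In the vector-matrix-vector problem a query is a pair $u,v$, and the answer is the single value
$u^\tr Mv$. Henzinger \emph{et al.}~\cite{HKNS15} derived lower bounds for many dynamic problems from the
conjecture that, over the Boolean semiring, such queries need nearly quadratic time. Several related
conjectures, including hinted versions of this one, were recently refuted by Alman and Vassilevska
Williams~\cite{AV26}. This adds to the interest in bounds that need no hypothesis.

Such bounds are proved in Yao's cell probe model~\cite{Yao81}, which counts only accesses to memory cells of
$w$ bits. Here the Boolean problem is easier than conjectured. Larsen and Williams~\cite{LW17} solved it with
$\tilde O(n^{7/4})$ probes, and Chakraborty, Kamma and Larsen~\cite{CKL18} with $\tilde O(n^{3/2})$. The
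latter paper asks for the true cell probe complexity of matrix-vector multiplication, and in particular for a
lower bound of $n^{1+\Omega(1)}$ and its consequences for other problems. It proves such bounds for data
structures that obey two restrictions: they use little extra space, and they store the matrix in its original
form. We show that over finite fields the first restriction is enough. We begin with a review of what was
known, stated for $\F_2$.

\paragraph{General Data Structures.}
The main tool for static lower bounds is cell sampling~\cite{PTW10,Lar12}. One keeps a random subset of the
memory and argues that the queries which can still be answered reveal too much. Clifford, Gr{\o}nlund and
Larsen~\cite{CGL15} applied it to $Mv$. For $u^\tr Mv$, Natarajan Ramamoorthy and Rashtchian~\cite{NR20}
used it to improve a bound of Chattopadhyay \emph{et al.}~\cite{CKLM18}. With linear space these results
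give $\Omega(n)$ probes, which is just the length of a query. Their proofs keep at most a constant fraction
of the memory, and gain nothing as the space approaches $n^2$ bits. Whether linear space forces a query to
read a constant fraction of the memory is described in~\cite{NR20} as a central open question.

\paragraph{Systematic Data Structures.}
A data structure has \emph{redundancy} $r$ if it uses $r$ bits more than the information theoretic minimum
$\Pi$. It is \emph{succinct} if $r=o(\Pi)$, and \emph{systematic} if it consists of the input itself and $r$
additional bits. For systematic data structures with $r\ge n$, Chakraborty, Kamma and Larsen showed that a
$u^\tr Mv$ query over $\F_2$ must read $\Omega(n^3/(r\lg n))$ entries. The logarithm was removed
in~\cite{NR20} for the case that the additional bits and the query algorithm are linear. See~\cite{GHLPY26}
for recent work on this model. The proofs for $u^\tr Mv$ depend on knowing which locations hold which rows of
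the matrix.

\paragraph{Non-Systematic Data Structures.}
A general succinct data structure may store any encoding of its input. Natural examples are the inverse of
$M$, an in-place factorization, or $M$ written in another basis of the space of matrices. This freedom can
matter a great deal: for rank queries it allows much smaller redundancy than any systematic structure
achieves~\cite{Pat08}. Lower bounds that hold for all encodings were first proved by G\'al and
Miltersen~\cite{GM07}, and later by Golynski~\cite{Gol09} and P\u{a}tra\c{s}cu and Viola~\cite{PV10}, among
others. For our problem the method of G\'al and Miltersen gives about $n^2/r$ bit probes. So a single spare
row of memory already brings the known bounds down to the length of a query.

\subsection{Our Results}

Our main theorem holds for all encodings, all finite fields and all families of matrices.

\begin{theorem}\label{thm:uMv}
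Let $\M\subseteq\F_q^{n\times n}$ and $\Pi=\lg|\M|$. Suppose that the matrices of $\M$ are encoded in
$\Pi+r$ bits, in cells of $w$ bits, where $r+w\le\Pi/1000$. If an algorithm that never errs computes
$u^\tr Mv$ for all $M\in\M$ and $u,v\in\F_q^n$ with at most $t$ probes in expectation, then
\[
t\ \ge\ 10^{-4}\cdot\min\left\{\frac{\Pi}{w},\ \frac{\Pi^2}{n(r+w)}\right\}.
\]
In particular, for $\M=\F_q^{n\times n}$ we have $t=\Omega\big(n^3\lg^2q/(r+wn\lg q)\big)$.
\end{theorem}

For $q=2$ and $w=O(\lg n)$, the theorem gives $t=\Omega(n^{1+\varepsilon})$ at redundancy
$n^{2-\varepsilon}$, for every fixed $0<\varepsilon<1$. For $r=O(wn)$ it gives $t=\Omega(n^2/w)$, which is
optimal because it is the size of the memory. The same bounds hold for $Mv$, and for any family of
$2^{\Omega(n^2)}$ matrices, such as the invertible or the symmetric ones.

The theorem also covers the systematic model of~\cite{CKL18}, in which the $r$ additional bits are read for
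free. Indeed, the matrices that share the most popular value of these bits form a family with
$\Pi\ge n^2-r$, and this family is stored in $n^2$ bits. So we remove both the logarithmic loss
in~\cite{CKL18} and the linearity assumption in~\cite{NR20}.

For the matrix-vector problem we can allow errors at almost no cost.

\begin{theorem}\label{thm:Mv}
There is an absolute constant $c>0$ for which the following holds. Suppose that the matrices of
$\F_q^{n\times n}$ are encoded in $n^2\lg q+r$ bits, in cells of $w$ bits, where
$r+wn\lg(nq)\le cn^2\lg q$. If a randomized algorithm computes $Mv$ with probability at least $2/3$, for
every $M$ and $v$, using at most $t$ probes, then
\[
t=\Omega\left(\frac{n^3\lg^2q}{r+wn\lg(nq)}\right).
\]
\end{theorem}

The usual reductions to dynamic problems spend $\Theta(n)$ operations and $\Theta(n)$ bits of memory on each
query. The trade-off $tr=\Omega(n^2)$ therefore says nothing about those problems. Theorem~\ref{thm:uMv}
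gives polynomial bounds, however the data structure represents its input.

\begin{corollary}\label{cor:dynamic}
There is an absolute constant $c>0$ such that the following bounds hold for deterministic data structures
whenever $n\ge1/c$ and $r+w\le cn^2\lg q$, where $q=2$ in the second item.
\begin{enumerate}
\item Maintaining an $n\times n$ matrix over $\F_q$ in $n^2\lg q+r$ bits, under entry updates and
singularity queries, takes amortized $\Omega\big(n^2\lg^2q/(r+wn\lg q)\big)$ probes per operation. If an
update may replace a row or a column, the bound is $n$ times larger.
\item Maintaining a graph on $n$ vertices in $\binom n2+r$ bits, under edge updates and queries for the
parity of the number of triangles, takes amortized $\Omega\big(n^2/(r+wn)\big)$ probes per operation.
\end{enumerate}
\end{corollary}

The first item applies to determinant and rank as well. With row and column updates and $O(n)$ spare words,
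it shows that reading the whole memory in each operation is optimal up to a constant factor.

These results do not settle the general question of~\cite{CKL18}. When $r$ is a constant fraction of $n^2$
they give only the known $\Omega(n)$. They do not apply to the Boolean semiring, and we do not know whether
Theorem~\ref{thm:uMv} holds with bounded error.

\paragraph{Techniques.}
Erase about $r/w$ random cells. Over $\F_2$, a $2^{-k}$ fraction of the queries survives, where
$k\approx rt/n^2$. The survivors may all lie in a subspace of codimension $k$, so the remaining cells may
miss $kn$ bits of $M$. Comparing this with the $r$ erased bits, as cell sampling does, gives only
$t=\Omega(n)$.

We look instead at the effect of erasing \emph{one more} cell. Once enough cells are gone, a further cell is
almost independent of those that remain. It follows that any summary of the remaining cells which holds most
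of the information in $M$ must change with constant probability at each new erasure. On the other hand, the
survivors provide such a summary, namely $M$ restricted to a large subspace or variety. When that object
changes it loses a dimension, and it has few dimensions to lose. So it changes rarely, which is a
contradiction. Most of the work lies in choosing the object from the remaining cells alone, with no memory of
the order of the erasures.

Several ingredients come from elsewhere. The first half of the argument combines Han's
inequality~\cite{Han78} with the conditional entropy of a cell under random erasures, known in coding theory
as the EXIT function (see~\cite{KKMPSU17}). The variety that we use is the one that defines geometric
rank~\cite{KMZ20}, and bounding its codimension by counting points follows~\cite{CM21,AKZ21}. For
Theorem~\ref{thm:Mv} we need a randomized rule whose output is stable under small changes of its input, in
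the spirit of replicable learning~\cite{ILPS22}. We build it from the exponential mechanism~\cite{MT07} and
the Edwards--Sokal coupling~\cite{ES88}.

\section{Preliminaries}

\paragraph{Notations.}
We write $[m]=\{1,\dots,m\}$, and $z_S$ for the restriction of a string $z$ to the positions in $S$. The
logarithms $\lg$ and $\ln$ are to bases $2$ and $e$. Entropies are measured in bits. Statistical distance is
denoted by $\Delta$.

\paragraph{Data Structures.}
An encoding is a map $Z\colon\M\to(\{0,1\}^w)^s$. Its redundancy is $r=sw-\Pi$. A query algorithm probes
cells adaptively and has unlimited computation. The answers to all queries determine $M$, so every encoding
that we consider is injective. A set $P\subseteq[s]$ is a \emph{certificate} for a matrix $M$ and a query $x$
if all $M'\in\M$ with $Z(M')_P=Z(M)_P$ give the same answer to $x$. If an algorithm never errs, then the
cells probed in any of its executions form a certificate.

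\paragraph{Information Theory.}
We use the standard properties of entropy and mutual information~\cite{CT06}, and Pinsker's inequality
$\Delta(\pi,\pi')^2\le\frac12D(\pi\|\pi')$, where $D(\pi\|\pi')=\sum_a\pi(a)\ln(\pi(a)/\pi'(a))$. Let $h$
be the binary entropy function. We also need the following known continuity bound.

\begin{proposition}\label{prop:cont}
Let $\xi,\hat\xi$ take values in $\{0,1\}^w$, and let the pairs $(\xi,\zeta)$ and $(\hat\xi,\hat\zeta)$ have
statistical distance $\gamma$. Then $H(\hat\xi\mid\hat\zeta)\ge H(\xi\mid\zeta)-\gamma w-h(\gamma)$.
\end{proposition}
\begin{proof}
Couple the pairs so that they are equal on an event $G$ of probability $1-\gamma$. Then
\[
H(\hat\xi\mid\hat\zeta)\ge\Pr[G]\,H(\xi\mid\zeta,G)\ge H(\xi\mid\zeta,1_G)-\gamma w
\ge H(\xi\mid\zeta)-h(\gamma)-\gamma w.\qedhere
\]
\end{proof}

\paragraph{Algebraic Geometry.}
Let $\Fbar$ be the algebraic closure of $\F_q$. A \emph{variety} is the set of common zeros in $\Fbar^{2n}$
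of some polynomials. Its \emph{components} are its maximal irreducible subvarieties, and there are finitely
many of them. An irreducible variety $X$ has a dimension, which is the largest number of coordinate functions
that are algebraically independent on $X$. We put $\codim X=2n-\dim X$. It also has a degree $\deg X$, a
positive integer that equals $1$ for a point and for the whole space. We use Krull's principal ideal theorem
and B\'ezout's inequality in the following form (see~\cite[Chapter I]{Har77} and~\cite{Hei83}).

\begin{theorem}\label{thm:bezout}
Let $X$ be irreducible, and let $f$ be a polynomial of degree at most $d$ that does not vanish identically on
$X$. Then all components of $X\cap\{f=0\}$ have dimension $\dim X-1$, and their degrees sum to at most
$d\cdot\deg X$.
\end{theorem}

\section{Stable Summaries of Partially Erased Memory}\label{sec:stable}

This section contains the argument that is common to both lower bounds. It uses nothing about matrices. Fix
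an injective encoding of $\M$ with redundancy $r$, and integers $t$ and $T$ with
\begin{equation}\label{eq:params}
t\le s/1000,\qquad 100(r/w+1)\le T\le s/8.
\end{equation}

\paragraph{The Erasure Process.}
Let $M$ be uniform in $\M$ and write $Z=Z(M)$. Let $x$ be a further random variable, and let $P\subseteq[s]$
be a set of exactly $t$ cells that is determined by $(M,x)$. Later $x$ will be a random query and $P$ the
cells that it needs. Given $(M,x)$, let $j_1,\dots,j_{2T}$ be a uniformly random sequence of distinct cells
outside $P$. Define
\[
C_i=\{j_1,\dots,j_i\},\qquad Y_i=(C_i,\,Z_{[s]\setminus C_i}),\qquad k=6Tt/s.
\]
We call $Y_i$ the \emph{view} at time $i$. The erasures avoid $P$, but this reveals little.

\begin{claim}\label{clm:info}
For every $i\le2T$ we have $I(M,x\,;C_i)\le k$.
\end{claim}
\begin{proof}
We have $H(C_i)\le\lg\binom si$ and $H(C_i\mid M,x)=\lg\binom{s-t}i$. Since $t+2T\le s/2$, the difference is
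\[
\sum_{m=0}^{i-1}\lg\Big(1+\frac t{s-t-m}\Big)\le2T\lg\Big(1+\frac{2t}s\Big)\le k.\qedhere
\]
\end{proof}

\paragraph{Summaries.}
A \emph{summary} assigns to each possible view $y$ a distribution $\mu_y$ on a finite set of labels. Whenever
we draw a label from $\mu_{Y_i}$, we do so with fresh randomness. The next lemma says that a summary which is
rarely affected by the next erasure misses at least half of the input.

\begin{lemma}\label{lem:stable}
Let $T\le i<2T$ and suppose that $\E\,\Delta(\mu_{Y_i},\mu_{Y_{i+1}})\le1/50$. If $L$ is drawn from
$\mu_{Y_i}$, then $H(M\mid L)\ge\Pi/2$.
\end{lemma}
\begin{proof}
Write $j=j_{i+1}$ and draw $L'$ from $\mu_{Y_{i+1}}$. We first show that the cell erased last is almost
uniform, even given $L'$. Conditioned on $(M,C_{i+1})$, the index $j$ is uniform in $C_{i+1}$. The label $L'$
is independent of $(M,j)$ given $Y_{i+1}$. Hence subadditivity of entropy gives
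\[
H(Z_j\mid j,Y_{i+1},L')=H(Z_j\mid j,Y_{i+1})\ge\frac{H(Z\mid Y_{i+1})}{i+1}.
\]
By injectivity and Claim~\ref{clm:info},
\[
H(Z\mid Y_{i+1})\ge H(M\mid C_{i+1})-(s-i-1)w\ge\Pi-k-(s-i-1)w=(i+1)w-r-k.
\]
By~\eqref{eq:params} we have $r/T\le0.01w$ and $k/T\le0.006$. Therefore
\begin{equation}\label{eq:free}
H(Z_j\mid j,Y_{i+1},L')\ge0.98w.
\end{equation}

Next, let $\hat\jmath$ be a uniformly random cell outside $C_i$, independent of everything else given $C_i$.
We compare the tuples $(M,C_i,j,L')$ and $(M,C_i,\hat\jmath,L)$. Replacing $L'$ by $L$ changes the
distribution by at most $1/50$. Given $(M,x,C_i,L)$, the index $j$ is uniform outside $C_i\cup P$. So
replacing $j$ by $\hat\jmath$ changes the distribution by at most $t/(s-i)\le0.002$. The two tuples thus have
distance at most $0.022$. Since $h(0.022)<0.153$ and $w\ge1$, Proposition~\ref{prop:cont}
and~\eqref{eq:free} imply
\begin{equation}\label{eq:fresh}
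H\big(Z_{\hat\jmath}\mid\hat\jmath,C_i,Z_{[s]\setminus(C_i\cup\{\hat\jmath\})},L\big)\ge0.8w.
\end{equation}

Finally, fix a value $C$ of $C_i$. By the chain rule, and because conditioning does not increase entropy,
\[
\sum_{m\notin C}H\big(Z_m\mid Z_{[s]\setminus(C\cup\{m\})},L,C_i=C\big)
\le H\big(Z_{[s]\setminus C}\mid L,C_i=C\big)\le H(M\mid L,C_i=C).
\]
Averaged over $C$, the left side is $s-i$ times the entropy in~\eqref{eq:fresh}. We conclude that
$H(M\mid L)\ge0.8w(s-i)\ge0.6sw\ge\Pi/2$.
\end{proof}

\section{Lower Bound on Vector-Matrix-Vector Problem over \texorpdfstring{$\F_q$}{Fq}}\label{sec:uMv}

In this section we prove Theorem~\ref{thm:uMv}. An algorithm as in that theorem provides certificates of size
at most $t$, so it suffices to prove the following form.

\begin{repA}
Suppose that $r+w\le\Pi/1000$, and that every $M\in\M$ and every query $(u,v)$ have a certificate of size at
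most $t$. Then $t\ge10^{-4}\min\{\Pi/w,\ \Pi^2/(n(r+w))\}$.
\end{repA}

The span of the surviving matrices $uv^\tr$ is not a useful summary, because it lives in dimension $n^2$ and
can shrink too many times. We use instead an irreducible variety of pairs $(u,v)$, which lives in dimension
$2n$.

\paragraph{Weights of Varieties.}
For $\beta\ge1$, let the \emph{$\beta$-weight} of an irreducible variety $X$ be
$\deg X\cdot\beta^{-\codim X}$. For a variety $V$, let $\Phi_\beta(V)$ be the total $\beta$-weight of its
components.

\begin{claim}\label{clm:cut}
Let $1\le d\le\beta$, and let $V'$ be the set of common zeros in $V$ of finitely many polynomials of degree
at most $d$. Let $a$ be the total $\beta$-weight of those components of $V$ that are contained in $V'$. Then
\[
\Phi_\beta(V')\le a+\frac d\beta\big(\Phi_\beta(V)-a\big)\le\Phi_\beta(V).
\]
\end{claim}
\begin{proof}
Start from the list of components of $V$ and impose the equations one at a time. By
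Theorem~\ref{thm:bezout}, an equation either leaves an irreducible variety unchanged, or replaces it by
irreducible varieties whose total weight is at most $d/\beta\le1$ times its own. The second case occurs at
least once for every component that is not contained in $V'$. In the end we have finitely many irreducible
varieties with union $V'$, and the components of $V'$ are among them.
\end{proof}

Call $V$ \emph{bilinear} if it is the set of common zeros of some forms $u^\tr Dv$ with
$D\in\F_q^{n\times n}$. Such a variety contains the origin. Applying Claim~\ref{clm:cut} to the whole space
gives $0<\Phi_4(V)\le\Phi_2(V)\le1$. The weight cannot be much smaller than the density of points over $\F_q$.

\begin{claim}\label{clm:points}
If a bilinear variety $V$ contains $\delta q^{2n}$ points of $\F_q^{2n}$, then
$\lg\frac1{\Phi_4(V)}\le\frac8{\lg q}\lg\frac1\delta$.
\end{claim}
\begin{proof}
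By two applications of the Cauchy--Schwarz inequality, at least a $\delta^4$ fraction of the tuples
$(u,u',v,v')\in\F_q^{4n}$ satisfy $\{u,u'\}\times\{v,v'\}\subseteq V$. Fix
$\alpha\in\F_{q^2}\setminus\F_q$. By bilinearity each such tuple gives a point $(u+\alpha u',v+\alpha v')$ of
$V$, and these points are distinct. So the finite variety $V'=V\cap\F_{q^2}^{2n}$ satisfies
$\Phi_{q^2}(V')=|V'|q^{-4n}\ge\delta^4$.

The variety $V'$ is cut out of $V$ by the equations $z^{q^2}=z$, one for each coordinate $z$. Let $b$ be the
least codimension of a component of $V$. Claim~\ref{clm:cut} with $d=\beta=q^2$ gives
\[
\delta^4\le\Phi_{q^2}(V)\le(2/q^2)^b\,\Phi_2(V)\le q^{-b}.
\]
Thus $b\le4\lg(1/\delta)/\lg q$, and the claim follows from $\Phi_4(V)\ge4^{-b}$.
\end{proof}

\paragraph{The Summary.}
Assume for now that $t$ is an integer with $t\le s/5000$, and let $T=\lceil100(r/w+1)\rceil$. Then
$T\le101(r+w)/w\le s/8$, so~\eqref{eq:params} holds. Run the erasure process with a query $x$ that is uniform
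in $\F_q^{2n}$ and independent of $M$, and with a certificate $P$ for $M$ and $x$, padded to size $t$.

A matrix of $\M$ is \emph{consistent} with a view if its encoding agrees with the cells in that view. For a
view $y$, define the bilinear variety
\[
V(y)=\big\{(u,v)\in\Fbar^{2n}:\ u^\tr M'v\text{ is the same for all }M'\text{ consistent with }y\big\}.
\]
To draw from $\mu_y$, choose a component $X$ of $V(y)$ with probability proportional to its $4$-weight. The
label is $(X,f)$, where $f\colon X\to\Fbar$ is the function $u^\tr M'v$ for any consistent $M'$. Write
$V_i=V(Y_i)$ and $\phi_i=\Phi_4(V_i)$.

\begin{claim}\label{clm:potential}
For every $i\le2T$ we have $\E\lg(1/\phi_i)\le8k/\lg q$.
\end{claim}
\begin{proof}
Let $\delta_i$ be the fraction of $\F_q^{2n}$ that lies in $V_i$. No cell of the certificate is erased, so
$x\in V_i$. Since $V_i$ is determined by $(M,C_i)$, Claim~\ref{clm:info} gives
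\[
2n\lg q-k\le H(x\mid M,C_i)\le\E\lg(\delta_iq^{2n}).
\]
Hence $\E\lg(1/\delta_i)\le k$, and we apply Claim~\ref{clm:points}.
\end{proof}

The next two lemmas show that the summary is stable and that it is informative.

\begin{lemma}\label{lem:uMv-stable}
There is an $i$ with $T\le i<2T$ and $\E\,\Delta(\mu_{Y_i},\mu_{Y_{i+1}})\le1/50$.
\end{lemma}
\begin{proof}
Every matrix consistent with $Y_i$ is consistent with $Y_{i+1}$. So $V_{i+1}$ is cut out of $V_i$ by
equations of degree $2$. Let $a$ be the $4$-weight of the components of $V_i$ that are contained in
$V_{i+1}$. Claim~\ref{clm:cut} gives $\phi_i-a\le2(\phi_i-\phi_{i+1})$.

Each of these components is also a component of $V_{i+1}$. It carries the same function $f$ at both times,
namely the restriction of $u^\tr Mv$. Since $\phi_{i+1}\le\phi_i$, it is at least as likely under
$\mu_{Y_{i+1}}$ as under $\mu_{Y_i}$. Therefore
\[
\Delta(\mu_{Y_i},\mu_{Y_{i+1}})\le1-\frac a{\phi_i}\le2\Big(1-\frac{\phi_{i+1}}{\phi_i}\Big)
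\le2\lg\frac{\phi_i}{\phi_{i+1}}.
\]
The sum over $T\le i<2T$ telescopes. By $\phi_T\le1$ and Claim~\ref{clm:potential}, its expectation is at
most $16k$. So some term has expectation at most $16k/T=96t/s\le1/50$.
\end{proof}

\begin{lemma}\label{lem:uMv-info}
If $i\le2T$ and $L$ is drawn from $\mu_{Y_i}$, then $H(M\mid L)\le8nk$.
\end{lemma}
\begin{proof}
Let $L=(X,f)$ and $b=\codim X$. Choose $I_1,I_2\subseteq[n]$ with $|I_1|+|I_2|=2n-b$ such that the
coordinates $u_m$ for $m\in I_1$ and $v_m$ for $m\in I_2$ are algebraically independent on $X$. A nonzero
bilinear form supported on $I_1\times I_2$ cannot vanish on $X$. So $M$ is determined by $f$ and by its
entries outside $I_1\times I_2$, of which there are at most $nb$. Hence $H(M\mid L)\le n\lg q\cdot\E[b]$. By
Jensen's inequality,
\[
\E[b\mid Y_i]\le\lg\E[2^b\mid Y_i]=\lg\frac{\Phi_2(V_i)}{\Phi_4(V_i)}\le\lg\frac1{\phi_i}.
\]
The lemma now follows from Claim~\ref{clm:potential}.
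\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uMv}]
We may round $t$ down to an integer. If $t>s/5000$ we are done, because $s\ge\Pi/w$. Otherwise
Lemmas~\ref{lem:stable}, \ref{lem:uMv-stable} and~\ref{lem:uMv-info} give $\Pi/2\le8nk=48nTt/s$. Since
$s\ge\Pi/w$ and $T\le101(r+w)/w$,
\[
t\ge\frac{s\Pi}{96nT}\ge\frac{\Pi^2}{10^4\,n(r+w)}.\qedhere
\]
\end{proof}

\subsection{Lower Bounds for Dynamic Problems}

We now derive Corollary~\ref{cor:dynamic}. A dynamic data structure keeps nothing between operations except
its $s$ cells, and both reads and writes count as probes. It has amortized time $\tau$ if every sequence of
$m$ operations takes at most $\tau m+B$ probes, where $B$ is independent of the sequence but may depend on
$n$, $q$ and $w$. The two gadgets below are standard; compare~\cite{HKNS15}.

\begin{proof}[Proof of Corollary~\ref{cor:dynamic}]
In each case we choose a family $\M$ of $(n-1)\times(n-1)$ matrices and an input $A(M)$ for every $M\in\M$.
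For all $u,v$ and every $z\in\F_q$ we give a \emph{test}. This is a sequence of at most $m$ operations that
does not depend on $M$, restores the input $A(M)$, and whose outputs tell whether $u^\tr Mv=z$.

For every $M$ there is a reachable memory state with input $A(M)$ from which all tests take at most $2\tau m$
probes. Otherwise we could run expensive tests forever and violate the amortized bound. Let $Z(M)$ be such a
state. The cells probed by the test for $z=u^\tr Mv$ form a certificate, because the test runs identically on
every $Z(M')$ that agrees with $Z(M)$ on them. So $2\tau m$ obeys the lower bound of Theorem~\ref{thm:uMv}.

For the first item, let $\M$ consist of the invertible matrices, so that $\Pi\ge(n-1)^2\lg q-2$. Let $A(M)$
be $M^{-1}$ with a zero row and a zero column appended. The test fills in this row and column, asks whether
the matrix is singular, and clears them. It is correct because
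\[
\det\begin{pmatrix}M^{-1}&v\\u^\tr&z\end{pmatrix}=\det(M^{-1})\cdot(z-u^\tr Mv).
\]
The redundancy of $Z$ is at most $r+2n\lg q+2$, so $\tau m=\Omega(n^3\lg^2q/(r+wn\lg q))$. We have $m=O(n)$
for entry updates, and $m=O(1)$ for row and column updates.

For the second item, let $\M$ consist of the adjacency matrices of graphs on $n-1$ vertices, viewed over
$\F_2$. Let $A(M)$ be the graph together with one isolated vertex. For $u\in\F_2^{n-1}$ let $g(u)$ be the
number of edges inside the support of $u$. Joining the extra vertex to this support adds exactly $g(u)$
triangles, and
\[
u^\tr Mv\equiv g(u+v)+g(u)+g(v)\pmod2.
\]
So a test needs four queries and $O(n)$ updates. The redundancy of $Z$ is $r+n-1$, and hence
$\tau=\Omega(n^2/(r+wn))$.
\end{proof}

\section{Lower Bound for Randomized Query Algorithms}\label{sec:Mv}

In this section $\M=\F_q^{n\times n}$ and $\Pi=n^2\lg q$. We recall the statement to be proved.

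\begin{repB}
If $r+wn\lg(nq)\le c\Pi$ and $Mv$ can be computed with probability at least $2/3$ using at most $t$ probes,
then $t=\Omega\big(n^3\lg^2q/(r+wn\lg(nq))\big)$.
\end{repB}

The summary of Section~\ref{sec:uMv} is of no use here, since a view need not determine any answer exactly.
We would like to use a subspace that contains most of the surviving query-answer pairs. A fixed threshold for
``most'' is unstable, as many directions may stay close to it. We therefore draw a short random hint which
creates a gap around the threshold, and whose distribution changes slowly.

\paragraph{Surviving Runs.}
By taking the majority of a constant number of repetitions, we may assume that the error probability is at
most $\varepsilon=10^{-4}$. Assume for now that the resulting query time is an integer $t\le s/1000$. For
each $v$, the algorithm is a distribution over finitely many decision trees. We pad the trees so that they
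always probe exactly $t$ distinct cells. Let $Q=q^\ell$ be the least power of $q$ that is at least
$10^{10}n^2$, and put
\[
\lambda=100n\ln Q,\qquad T=\big\lceil100(r/w+1)+40000\,n\ln Q\big\rceil.
\]
Then $\ln Q=O(\lg(nq))$, and $\lambda/Q\le1/200$ because $\ln Q\le\sqrt Q$. If $c$ is small enough,
then~\eqref{eq:params} holds and $n\ge100$.

A \emph{run} consists of a uniform vector $v$ and a tree drawn by the algorithm for $v$. In the erasure
process, let $x$ be a run independent of $M$, and let $P$ be the set of cells that it probes in $Z$. The
\emph{point} of a run is the pair $(v,\text{output})$ in the space $W=\F_q^{2n}$. A run \emph{survives} in a
view $y$ if it never asks for an erased cell. The view determines which runs survive, and it determines their
points. Let $\sigma_y$ be the probability that a fresh run survives, and let $\nu_y$ be the distribution of
its point conditioned on survival. Write $\sigma_i$ and $\nu_i$ for these when $y=Y_i$. Finally, let
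$G=\{(v,Mv):v\in\F_q^n\}$ be the graph of $M$.

\begin{claim}\label{clm:martingale}
The sequence $\nu_i$ is a martingale with respect to the variables $(M,j_1,\dots,j_i)$. Moreover,
$\E\,\nu_i(W\setminus G)\le\varepsilon$ and $\E\lg(1/\sigma_i)\le k$.
\end{claim}
\begin{proof}
Given $M$, all runs that avoid $C_i$ produce the sequence $j_1,\dots,j_i$ with the same probability, and the
other runs never produce it. So, conditioned on $(M,j_1,\dots,j_i)$, the run $x$ is distributed as a fresh
run conditioned on survival. Thus $\nu_i$ is the conditional distribution of the point of $x$, which proves
the first two assertions. It also follows that $\E\lg(1/\sigma_i)=I(x\,;C_i\mid M)$, and this is at most $k$
by Claim~\ref{clm:info}.
\end{proof}

\paragraph{The Summary.}
Let $\nu$ be a distribution on $W$. A \emph{$\nu$-sample} is a random set $A\subseteq W$ that contains each
point $p$ independently with probability $1-e^{-\lambda\nu(p)}$. A \emph{hint} is a linear map
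$a\colon W\to\F_q^\ell$. There are $Q^{2n}$ hints. Define a distribution on hints by
\[
\pi_\nu(a)=\frac{e^{-\lambda\nu(W\setminus\ker a)}}{\Psi(\nu)},\qquad\text{where}\qquad
\Psi(\nu)=\sum_ae^{-\lambda\nu(W\setminus\ker a)}.
\]
The zero hint contributes $1$ to the sum, so $1\le\Psi(\nu)\le Q^{2n}$. We define a random subspace $L$ as
follows. Draw $a$ from $\pi_\nu$, let $A$ be the intersection of an independent $\nu$-sample with $\ker a$,
and put $L=\spn A$. Denote the distribution of $L$ by $\mu[\nu]$. Our summary is $\mu_y=\mu[\nu_y]$.

Let $p_\nu(A)$ be the probability that a $\nu$-sample equals $A$. A $\nu$-sample lies in $\ker a$ with
probability $e^{-\lambda\nu(W\setminus\ker a)}$. Hence the pair $(a,A)$ has probability
$p_\nu(A)/\Psi(\nu)$ if $A\subseteq\ker a$, and probability $0$ otherwise. This has two consequences.
\begin{enumerate}
\item[(i)] The set $A$ has probability $p_\nu(A)\,Q^{2n-\dim\spn A}/\Psi(\nu)$.
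\item[(ii)] Given $A$, the hint is uniform among the maps that vanish on $L$. In particular, each point
outside $L$ lies in $\ker a$ with probability $1/Q$.
\end{enumerate}
Property (ii) is the gap that we wanted. It lets us deduce the stability of $L$ from that of the hint.

\begin{claim}\label{clm:hint}
For all distributions $\nu,\nu'$ on $W$ we have
$\Delta(\mu[\nu],\mu[\nu'])\le2\Delta(\pi_\nu,\pi_{\nu'})+2\lambda/Q$.
\end{claim}
\begin{proof}
Given a hint $a$, intersect a $\nu$-sample and an independent $\nu'$-sample with $\ker a$. Call the results
$A$ and $A'$, and their spans $L$ and $L'$. Let $\Pr$ and $\Pr'$ denote probabilities when $a$ is drawn from
$\pi_\nu$ and from $\pi_{\nu'}$, respectively. These two laws have distance $d=\Delta(\pi_\nu,\pi_{\nu'})$.

Under $\Pr$, property (ii) shows that the expected number of points of $A'$ outside $L$ is at most
$\lambda/Q$. Thus $\Pr[L'\not\subseteq L]\le\lambda/Q$. By symmetry $\Pr'[L\not\subseteq L']\le\lambda/Q$,
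and so $\Pr[L\ne L']\le2\lambda/Q+d$. Under $\Pr$, the distribution of $L$ is $\mu[\nu]$, and the
distribution of $L'$ is within $d$ of $\mu[\nu']$.
\end{proof}

\begin{lemma}\label{lem:Mv-stable}
There is an $i$ with $T\le i<2T$ and $\E\,\Delta(\mu_{Y_i},\mu_{Y_{i+1}})\le1/50$.
\end{lemma}
\begin{proof}
Write $\pi_i=\pi_{\nu_i}$. By definition,
\[
D(\pi_i\|\pi_{i+1})=\lambda\sum_a\pi_i(a)\,(\nu_{i+1}-\nu_i)(W\setminus\ker a)
+\ln\Psi(\nu_{i+1})-\ln\Psi(\nu_i).
\]
The first term has expectation zero by Claim~\ref{clm:martingale}, and the other two telescope. So the
expectations of $D(\pi_i\|\pi_{i+1})$ over $T\le i<2T$ sum to at most $2n\ln Q$. By the inequalities of
Pinsker and Jensen, some $i$ satisfies $\E\,\Delta(\pi_i,\pi_{i+1})\le\sqrt{n\ln Q/T}\le1/200$. The lemma
follows from Claim~\ref{clm:hint} and $\lambda/Q\le1/200$.
\end{proof}

It remains to show that $L$ is close to the graph of $M$, even though some runs give wrong answers.

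\begin{lemma}\label{lem:Mv-info}
If $i\le2T$ and $L$ is drawn from $\mu_{Y_i}$, then $H(M\mid L)\le nk+\Pi/10$.
\end{lemma}
\begin{proof}
Put $d_1=n-\dim(L\cap G)$ and $d_2=\dim L-\dim(L\cap G)$. The pair $(L,d_1)$ determines $d_2$. The subspace
$L\cap G$ is the kernel of a linear map $L\to\F_q^{d_2}$, so there are at most $q^{2nd_2}$ choices for it. It
determines $M$ on a subspace of codimension $d_1$, which leaves $q^{nd_1}$ choices for $M$. Hence
\begin{equation}\label{eq:count}
H(M\mid L)\le\lg(n+1)+n\lg q\cdot(\E\,d_1+2\,\E\,d_2).
\end{equation}

To bound $d_2$, fix $M$ and $Y_i$ and write $\nu=\nu_i$. We have $d_2\le\dim L-\dim\spn(A\cap G)$. Let
\[
S=\sum_Ap_\nu(A)\,Q^{2n-\dim\spn(A\cap G)}.
\]
By property (i), $\E\,Q^{d_2}\le S/\Psi(\nu)$. The parts of a $\nu$-sample inside and outside $G$ are
independent, and the second part is empty with probability $e^{-\lambda\nu(W\setminus G)}$. So
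\[
\Psi(\nu)=\sum_Ap_\nu(A)\,Q^{2n-\dim\spn A}\ge e^{-\lambda\nu(W\setminus G)}\,S.
\]
Jensen's inequality now gives $\E\,d_2\le\lambda\nu(W\setminus G)/\ln Q$. Averaging over $M$ and $Y_i$ with
Claim~\ref{clm:martingale}, we get $\E\,d_2\le100\varepsilon n=0.01n$.

To bound $d_1$, we show that $L$ has large measure. For fixed $\nu$, the definition of $\pi_\nu$ and
$\Psi(\nu)\ge1$ give
\[
\lambda\,\E\,\nu(W\setminus\ker a)\le\E\ln\frac1{\pi_\nu(a)}\le2n\ln Q.
\]
Also $\E\,\nu(\ker a\setminus L)\le1/Q$ by property (ii). Thus
$\E\,\nu_i(W\setminus(L\cap G))\le0.02+1/Q+\varepsilon\le0.022$. By Markov's inequality,
$\nu_i(L\cap G)\ge1/2$ except with probability $0.044$.

Under $\nu_i$, every query vector has probability at most $q^{-n}/\sigma_i$. The points of $L\cap G$ involve
$q^{n-d_1}$ query vectors, so $\nu_i(L\cap G)\le q^{-d_1}/\sigma_i$. It follows that
$d_1\lg q\le\lg(2/\sigma_i)$ except with probability $0.044$, and always $d_1\le n$. By
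Claim~\ref{clm:martingale},
\[
\lg q\cdot\E\,d_1\le k+1+0.044\,n\lg q.
\]
Substituting both bounds in~\eqref{eq:count} gives $H(M\mid L)\le nk+2n+0.064\,\Pi$. This proves the lemma,
since $n\ge100$ implies $2n\le0.02\,\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mv}]
If $t>s/1000$ after the error reduction, then $t=\Omega(n^2\lg q/w)$, which is at least the claimed bound.
Otherwise Lemmas~\ref{lem:stable}, \ref{lem:Mv-stable} and~\ref{lem:Mv-info} give $\Pi/2\le nk+\Pi/10$. Since
$k=6Tt/s$, $s\ge\Pi/w$ and $Tw=O(r+wn\lg(nq))$, we conclude that
\[
t\ge\frac{s\Pi}{15nT}=\Omega\left(\frac{n^3\lg^2q}{r+wn\lg(nq)}\right).\qedhere
\]
\end{proof}

\end{document}
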